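\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\King}{\mathrm{King}}

\title{Byzantine Agreement Without Secrets\\ via Small Influential Coalitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Without private channels, Byzantine agreement cannot be reached in a constant
expected number of rounds, even if the faulty parties are chosen in advance.
A static adversary that controls any constant fraction of the $n$ parties can
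prevent agreement for $(1/2-o(1))\log^*n$ rounds, with probability $1-o(1)$,
however long the messages are. The proof uses the perturbed measures from
Friedgut's note~\cite{F26} on influential coalitions. We also give a protocol
for this model that tolerates $t<n/3$ faults in $O(\log\log n)$ expected
rounds. The best previous bounds were a constant and $O(\log n)$.
\end{abstract}

\section{Introduction}
In the Byzantine agreement problem~\cite{PSL}, each of $n$ parties holds a
bit, and they must settle on one of these bits although $t$ of them cheat.
A deterministic protocol needs $t+1$ rounds~\cite{FL,DS}. With coins and
private channels, Feldman and Micali~\cite{FM} reach agreement in a constant
expected number of rounds for all $t<n/3$. Their protocol rests on secret
sharing, which raises the question of how much of the gain comes from
randomness and how much from secrecy. The \emph{full-information model}
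isolates this question: the adversary has unlimited computing power and reads
every message.

If the adversary may corrupt parties as the execution unfolds, then linearly
many faults force polynomially many rounds, by work of Bar-Joseph and
Ben-Or~\cite{BB}, recently sharpened by Efron~\cite{E}. A \emph{static}
adversary, which must choose the faulty parties at the start, is much weaker.
In 2006 Ben-Or, Pavlov and Vaikuntanathan~\cite{BPV} defeated it in
$O(\log n)$ expected rounds for $t\le(1/4-\varepsilon)n$, and Goldwasser,
Pavlov and Vaikuntanathan~\cite{GPV} did so for $t\le(1/3-\varepsilon)n$.
Twenty years later, \cite{E} still lists this as the best protocol.

Little was known in the other direction. Chor, Merritt and Shmoys~\cite{CMS}
showed that, with linearly many faults, a protocol fails to finish in $k$
rounds with probability at least $(ck)^{-k}$. These numbers have a finite sum,
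so they give only a constant bound on the expectation. Cohen, Haitner,
Makriyannis, Orland and Samorodnitsky~\cite{CHMOS} drew attention to the lack
of lower bounds on the expectation. They bounded the probability of halting in
one or two rounds when at least a quarter of the parties are faulty, and asked
what happens with fewer faults. So the basic problem remained open: against a
static full-information adversary with linearly many faults, does a constant
expected number of rounds suffice?

This note shows that it does not. The tool comes from the theory of influences.
Chattopadhyay and Gurumukhani~\cite{CG} recently proved Friedgut's conjecture
that, for every Boolean function on a product space, $o(n)$ coordinates can
force \emph{some} output, whatever the alphabet. Friedgut~\cite{F26} then
presented a short proof, which he credits to ChatGPT acting on his suggestions.
Its key step is to add two small atoms to each coordinate and slide mass from
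one to the other until the total influence is small.

Forcing an output seems useless for our problem. An agreement protocol is
allowed to have a biased output, and with the broadcast channel assumed in the
literature on coin flipping, agreement takes a single round. We therefore force
something else. For every outcome of the coins, the classical deterministic
argument finds a pattern of lost messages, from a fixed short list, on which
the protocol goes wrong. The position of this pattern in the list is a function
of the coins. A small coalition can make the position nearly constant, and the
adversary then knows in advance whom to corrupt. The coalition cannot choose
which value it forces, but here every value is equally good. Efron~\cite{E}
also combines a pattern of faults with a forcing argument. He forces a
prescribed rare event by adaptive corruptions, which a static adversary cannot
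do in general.

We also show that $O(\log n)$ was far from the truth, by giving a protocol
with $O(\log\log n)$ expected rounds and the optimal resilience $t<n/3$.
We do not determine the exact order of growth, which now lies between
$\log^*n$ and $\log\log n$.

\section{The statements and proofs}
Throughout, $n$ parties communicate in synchronous rounds over authenticated
point-to-point channels, with no trusted setup. In each round a party makes a
draw from a finite probability space and sends a message to every party,
including itself. There is no bound on the size of the space or the length of
the messages. Each party has an input bit and may at some point irrevocably
decide on a bit.

The adversary chooses the corrupt parties before the execution begins; the
others are honest. In each round it sees all messages sent by honest parties
and then chooses those of the corrupt parties. An execution \emph{succeeds
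within $k$ rounds} if, by the end of round $k$, all honest parties have decided
on the same bit, and this bit is the input of some honest party.
Logarithms are natural, $\exp^{(j)}$ is the $j$-fold iterate of $\exp$, and
$\log^*n$ is the least $j$ with $\exp^{(j)}(1)\ge n$.

\subsection{The statement of the theorems}
\begin{theorem}\label{thm:lower}
There is an absolute constant $C_0$ with the following property. Let $k\ge1$,
$0<\varepsilon\le1/6$ and
\[
 n\ge\exp^{(2k)}\bigl((k/\varepsilon)^{C_0k}\bigr).
\]
For every $n$-party protocol there are inputs, and a static adversary
corrupting at most $\varepsilon n$ parties, for which the execution succeeds
within $k$ rounds with probability at most $\varepsilon$.
\end{theorem}

One may take $\varepsilon=1/\log^*n$ and $k=(1/2-o(1))\log^*n$. Hence every
agreement protocol that tolerates $n/\log^*n$ static faults needs at least
$(1/2-o(1))\log^*n$ rounds in expectation.

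\begin{theorem}\label{thm:upper}
There is a protocol with the following properties against every static
adversary corrupting fewer than $n/3$ parties. Honest parties never decide on
different bits, or on a bit that is not the input of an honest party. They all
decide and halt within $O(\log\log n)$ rounds, both in expectation and with
probability $1-o(1)$. The computation in each round is polynomial in $n$.
\end{theorem}

\paragraph{Remark.}
The adversary in Theorem~\ref{thm:lower} sees only messages, and its parties
cheat only by choosing their coins and omitting messages.
Theorem~\ref{thm:upper} holds even if the adversary sees every coin as soon as
it is tossed. We make no attempt to optimize constants.

The first proof builds on the perturbed measures of~\cite{F26} and the chain
argument of~\cite{FL,DS}. The second is independent of the first, and builds
on Feige's lightest bin~\cite{Fe} and the use of committees
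in~\cite{RZ,BPV,GPV}.

\subsection{A small coalition can force one of many values}
\noindent\textbf{Commentary:}
The argument of~\cite{F26} starts by making a Boolean function monotone. Our
function has many values, and we need to hit one of them exactly;
\cite{FHHHZ} explains why this does not simply reduce to the Boolean case.
In place of monotonicity we let the two atoms stand for a player who minimizes
the function and a player who maximizes it. For a suitable perturbed measure,
with a few coordinates fixed, the value of the resulting game is nearly
constant. The coalition attains that value by playing both sides. We then pass
to several rounds by a backward induction of the kind used for short messages
in~\cite{RSZ,FHHHZ,CGRS}. In particular, the idea of steering the important
coordinates of later rounds into a fixed set appears in~\cite{CGRS}.

\medskip
For a finite probability space $X$ and $g:X^n\to\{0,1\}$, let $I_i(g)$ be the
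probability that $g$ is nonconstant on the fibre in direction $i$ through a
random point. (Points of measure zero are deleted from $X$.) We use the theorem
of~\cite{BKKKL} in the form given in~\cite[Theorem~3.4]{FK}; see
also~\cite{GJN}. There is an absolute constant $0<c\le1$ such that, if
$0<\delta<1$ and $I_i(g)\le\delta$ for all $i$, then
\begin{equation}\label{eq:bkkkl}
 \sum_i I_i(g)\ge c\,\min\{\E g,1-\E g\}\log(1/\delta).
\end{equation}

Put $A=4/c$, and let $(\Omega,\mu)$ be a finite probability space.
A \emph{$\rho$-random} subset of $[n]$ contains each element independently
with probability $\rho$.

\begin{lemma}\label{lem:one}
Let $0<\rho<1/2$ and $f:\Omega^n\to V$, where $|V|\le N$ for an integer $N$.
There are $v\in V$ and $S\subseteq[n]$ with $|S|\le\exp(AN/\rho^2)$ such that,
for $x\sim\mu^{\otimes n}$ and an independent $\rho$-random set $R$,
\[
 \Prob\bigl[f(z)=v\text{ for some $z$ that agrees with $x$ outside }
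 S\cup R\bigr]\ge1-\rho.
\]
\end{lemma}

\begin{proof}
Identify $V$ with a subset of $[N]$, and add two symbols $\ominus,\oplus$ to
$\Omega$. For $y\in(\Omega\cup\{\ominus,\oplus\})^n$, put
$G(y)=T_1T_2\cdots T_nf$. Here $T_i$ eliminates the $i$th variable: it
substitutes $y_i$ if $y_i\in\Omega$, takes the minimum over $\Omega$ if
$y_i=\ominus$, and takes the maximum if $y_i=\oplus$. The extrema are attained,
so
\begin{equation}\label{eq:attained}
 G(y)=f(z)\quad\text{for some $z\in\Omega^n$ with $z_i=y_i$ whenever
 $y_i\in\Omega$.}
\end{equation}
Write $y^{i\to a}$ for $y$ with its $i$th coordinate replaced by $a$. Since
$T_1,\ldots,T_{i-1}$ preserve pointwise inequalities,
\begin{equation}\label{eq:sandwich}
 G(y^{i\to\ominus})\le G(y)\le G(y^{i\to\oplus}).
\end{equation}

For $0\le\tau\le\rho/2$, set
\[
 \nu_\tau=(1-\rho)\mu+(\rho-\tau)\delta_\ominus+\tau\delta_\oplus.
\]
Given $S$ and $\tau$, let $Y$ equal $\oplus$ on $S$ and have independent
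coordinates with law $\nu_\tau$ elsewhere. Put
\[
 F(S,\tau)=\E\,G(Y),\qquad
 D_i=\E\bigl[G(Y^{i\to\oplus})-G(Y^{i\to\ominus})\bigr]\quad(i\notin S).
\]
Then $F$ is a polynomial in $\tau$, and
\begin{equation}\label{eq:moves}
 \frac{\partial F}{\partial\tau}(S,\tau)=\sum_{i\notin S}D_i,
 \qquad F(S\cup\{i\},\tau)-F(S,\tau)\ge\frac\rho2D_i.
\end{equation}
The identity is the product rule. The inequality follows
from~\eqref{eq:sandwich}, because $Y_i=\ominus$ with probability at least
$\rho/2$.

Let $K=2N/\rho$ and $\delta=\exp(-K/(c\rho))$, and fix a pair $(S,\tau)$
that maximizes
\[
 F(S,\tau)-K\tau-\frac{\rho\delta}{2}|S|.
\]
Since $1\le F\le N$, comparison with $(\emptyset,0)$ gives
$K\tau+\rho\delta|S|/2<N$. Hence $\tau<\rho/2$ and
$|S|\le K/\delta\le\exp(AN/\rho^2)$. Neither increasing $\tau$ nor enlarging
$S$ increases the objective, so~\eqref{eq:moves} yields
\[
 \sum_{i\notin S}D_i\le K,\qquad D_i\le\delta\quad\text{for all }i\notin S.
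\]

For $\theta\in[N-1]$, let $g_\theta$ be the indicator of $G(Y)>\theta$, as a
function of the coordinates outside $S$. By~\eqref{eq:sandwich}, it can be
nonconstant on a fibre only if
$G(Y^{i\to\ominus})\le\theta<G(Y^{i\to\oplus})$. Therefore
$\sum_\theta I_i(g_\theta)\le D_i$, and~\eqref{eq:bkkkl} applies to every
$g_\theta$. If $v\in V$ is a median of $G(Y)$, then
\[
 \Prob[G(Y)\ne v]\le\E|G(Y)-v|
 =\sum_\theta\min\{\E g_\theta,1-\E g_\theta\}
 \le\frac{K}{c\log(1/\delta)}=\rho.
\]
Finally, $Y$ can be generated from $x$ and $R$. Put $\oplus$ on $S$, replace
each coordinate in $R\setminus S$ independently by $\oplus$ with probability
$\tau/\rho$ and by $\ominus$ otherwise, and keep the rest of $x$. Whenever
$G(Y)=v$, \eqref{eq:attained} supplies the required $z$.
\end{proof}

Now suppose that independent points $x^1,\ldots,x^k\sim\mu^{\otimes n}$ are
revealed one at a time. A \emph{strategy for $B\subseteq[n]$} chooses, after
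seeing $x^1,\ldots,x^r$, a point $z^r\in\Omega^n$ that agrees with $x^r$
outside $B$.

\begin{lemma}\label{lem:many}
Let $0<\rho<1/2$, let $N\ge A/\rho^2$ be an integer, and let
$n\ge\exp^{(2k)}(4N^2)$. For every $f:(\Omega^n)^k\to V$ with $|V|\le N$,
there are $v\in V$, $B\subseteq[n]$ and a strategy for $B$ such that
\[
 |B|\le4k\rho n,\qquad \Prob[f(z^1,\ldots,z^k)=v]\ge1-2k\rho.
\]
\end{lemma}

\begin{proof}
Set $N_k=N$ and, for $r=k,\ldots,1$,
\[
 h_r=\exp(N_r^2),\qquad M_r=\lceil h_r/\rho\rceil,\qquad
 N_{r-1}=N_r2^{M_r}.
\]
With $u_r=4N_r^2$ we have $M_r\le e^{u_r/2}$, and so
$u_{r-1}=u_r4^{M_r}\le\exp^{(2)}(u_r)$. Thus $M_r\le u_0\le n$ for every $r$.
Partition $[n]$ into $M_r$ blocks of size at most $2n/M_r$, and let $\cU_r$ be
the family of unions of at most $h_r$ blocks. It has at most $2^{M_r}$ members,
each of size at most $2\rho n$, and every set of size at most $h_r$ lies in one
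of them.

We define $f_r:(\Omega^n)^r\to V_r$, with $|V_r|\le N_r$, starting from
$f_k=f$ and $V_k=V$. Given $z^1,\ldots,z^{r-1}$, apply Lemma~\ref{lem:one} to
$f_r(z^1,\ldots,z^{r-1},\cdot)$. It gives a value $w$ and a set $S$ of size at
most $\exp(AN_r/\rho^2)\le h_r$. Choose $U\in\cU_r$ containing $S$, and put
\[
 f_{r-1}(z^1,\ldots,z^{r-1})=(w,U)\in V_{r-1}:=V_r\times\cU_r.
\]
The function $f_0$ is a constant $v_0$. Writing $v_{r-1}=(v_r,U_r)$ for
$r=1,\ldots,k$ defines fixed values $v_r$ and fixed sets $U_r$. Let $v=v_k$.

Take independent $\rho$-random sets $R_1,\ldots,R_k$. In round $r$, change
$x^r$ on $U_r\cup R_r$ so that $f_r(z^1,\ldots,z^r)=v_r$ if this is possible,
and otherwise leave it alone. The pair $(x^r,R_r)$ is independent of
$z^1,\ldots,z^{r-1}$. Hence, given that
$f_{r-1}(z^1,\ldots,z^{r-1})=v_{r-1}$, round $r$ fails with probability at most
$\rho$. The total probability of failure is at most $k\rho$.

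By Markov's inequality, $\sum_r|R_r|\le2k\rho n$ with probability at least
$1/2$. Some fixed choice of the $R_r$ therefore satisfies this bound and has
failure probability at most $2k\rho$. Take $B=\bigcup_r(U_r\cup R_r)$.
\end{proof}

\subsection{A short chain of scenarios joins the two unanimous inputs}
\noindent\textbf{Commentary:}
This is the classical chain argument~\cite{FL,DS}, applied to groups of parties
so that the length of the chain does not depend on $n$. As in~\cite{CMS}, one
list of fault patterns serves for all outcomes of the coins. We first remove
private memory from the protocol in the standard way, by resampling a party's
coins given its messages. This is what lets the adversary work from the
messages alone.

\medskip
Fix a protocol, a number of rounds $k$, and a partition of the parties into
$g$ groups. A \emph{scenario} consists of an input bit for each group and a set
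of triples $(r,a,b)\in[k]\times[g]\times[g]$. Such a triple means that all
messages from group $a$ to group $b$ in round $r$ are lost. Group $a$ is
\emph{faulty} in the scenario if it is the sender in one of its triples.

Only finitely many $k$-round executions occur under scenarios, so we may
regard each party as a deterministic machine with a random tape drawn from a
finite space. The \emph{record} $H$ of party $i$ after $r$ rounds consists of
its input, the messages it has produced (lost or not), and the messages it has
received. A tape is \emph{consistent} with $H$ if, given that input and those
received messages, it produces the messages in $H$. Condition the tape on being
consistent with $H$. For $r<k$, let $P_i(H)$ be the resulting law of the next
vector of messages of party $i$. For $r=k$, let $q_i(H)$ be the resulting
probability that party $i$ has decided $1$.

Choose a finite probability space $(\Omega,\mu)$ of full support and maps
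$\phi_i(H,\cdot)$ that send $\mu$ to $P_i(H)$, for every party and every record
that can occur under a scenario. The product of all these laws will do.
A scenario $\sigma$ and a point $z=(z^1,\ldots,z^k)\in(\Omega^n)^k$ determine
a \emph{run}: in round $r$, party $i$ with record $H$ produces the messages
$\phi_i(H,z^r_i)$, and those not lost in $\sigma$ are delivered. This is well
defined, since at each stage every party has a consistent tape, and together
these tapes reproduce the run so far under $\sigma$.

Call two scenarios \emph{adjacent} if there is a group such that, for every
$z$, the two runs give the same final records to all parties outside that
group.

\begin{lemma}\label{lem:chain}
There is a sequence of scenarios $\sigma_0,\ldots,\sigma_L$, with
$L\le g(2g+1)^k$, such that all inputs are $0$ in $\sigma_0$, all inputs are
$1$ in $\sigma_L$, consecutive scenarios are adjacent, and each scenario has
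at most $k$ faulty groups.
\end{lemma}

\begin{proof}
Say that $\sigma$ and $\sigma'$ \emph{differ at $(r,b)$} if they differ only
in one triple $(r,a,b)$ or, when $r=0$, only in the input of group $b$. We
claim that they are then joined by a path of at most $(2g+1)^{k-r}$
adjacencies, in which each scenario has at most $k-r$ faulty groups besides
those of $\sigma$ and $\sigma'$.

Use downward induction on $r$. Let $\bar\sigma$ and $\bar\sigma'$ be obtained
by adding all triples $(r',b,b')$ with $r'>r$; for $r=k$ there are none.
These two scenarios are adjacent, because until the end of round $r$ only the
records of group $b$ differ, and afterwards nobody hears from that group.
Pass from $\sigma$ to $\bar\sigma$ by adding the missing triples one at a time,
applying the induction hypothesis to each addition. The extra faulty groups at
any moment are $b$ and at most $k-r-1$ others. Do the same for $\sigma'$.
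The total length is at most
\[
 1+2g\sum_{r'=r+1}^{k}(2g+1)^{k-r'}=(2g+1)^{k-r}.
\]
This proves the claim. Now start with no lost messages and all inputs $0$, and
use the claim with $r=0$ to change the inputs one group at a time.
\end{proof}

\subsection{Proof of Theorem 1}
\noindent\textbf{Commentary:}
Along the chain, the fraction of parties that decide $1$ moves in small steps.
Either it is wrong at one of the two ends, or somewhere it is far from both
$0$ and $1$. In each case a constant fraction of the parties is in trouble, so
the trouble survives the corruption of the small coalition that fixes its
location.

\medskip\noindent\textbf{Proof:}
Let $g=\lceil4k/\varepsilon\rceil$ and $\rho=\varepsilon/(8k)$. Partition the
parties into $g$ groups of size at most $2n/g\le\varepsilon n/(2k)$, and take
the chain of Lemma~\ref{lem:chain}. Put
\[
 a_j(z)=\frac1n\sum_{i=1}^n q_i(H_i),
\]
where $H_i$ is the final record of party $i$ in the run determined by
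$\sigma_j$ and $z$. Adjacency gives $|a_{j+1}(z)-a_j(z)|\le1/3$. Let $f(z)$ be
the least $j$ with $a_j(z)\ge1/3$, or $L$ if there is none. If $f(z)=j$, then
\begin{equation}\label{eq:middle}
 a_j(z)\ge\tfrac13\ \text{ unless }j=L,
 \qquad a_j(z)\le\tfrac23\ \text{ unless }j=0.
\end{equation}

Let $N=\max\{L+1,\lceil A/\rho^2\rceil\}$. Then
$4N^2\le(k/\varepsilon)^{C_0k}$ for a suitable absolute $C_0$, so
Lemma~\ref{lem:many} applies to $f$. It gives an index $v$, a set $B$ of at
most $\varepsilon n/2$ parties, and a strategy that achieves $f(z)=v$ with
probability at least $1-\varepsilon/4$.

Use the inputs of $\sigma_v$. The adversary corrupts $B$ and the faulty groups
of $\sigma_v$, at most $\varepsilon n$ parties in all. It keeps a record $H_i$
for every party, and in round $r$ it acts as follows.
\begin{enumerate}
\item For each honest $i$, it draws $x^r_i$ from $\mu$ conditioned on
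$\phi_i(H_i,x^r_i)$ being the vector of messages that $i$ has just sent.
For each corrupt $i$, it draws $x^r_i$ from $\mu$.
\item It applies the strategy to obtain $z^r$.
\item Each corrupt $i$ sends $\phi_i(H_i,z^r_i)$, omitting the messages that
are lost in $\sigma_v$.
\end{enumerate}
Since $z^r_i=x^r_i$ for honest $i$, the records are those of the run determined
by $\sigma_v$ and $z$.

Consider everything the adversary has seen and drawn up to the end of some
round. Given the honest tapes, the probability of this view is a factor that
does not depend on the tapes, times the product over honest $i$ of the
indicator that the $i$th tape is consistent with $H_i$. Given the view, the
honest tapes are therefore independent, each conditioned only on its own
record. This has two consequences. First, the next honest message vectors are
independent with laws $P_i(H_i)$, so each $x^r$ has law $\mu^{\otimes n}$
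independently of the past. Hence $f(z)=v$ with probability at least
$1-\varepsilon/4$. Second, given the final view, the honest parties have
decided $1$ independently with probabilities $q_i=q_i(H_i)$.

Fix a final view with $f(z)=v$, and recall that at most $n/6$ parties are
corrupt. If $v=L$, then all inputs are $1$ and a common decision $0$ is not a
success. Otherwise~\eqref{eq:middle} gives
$\sum_{i\text{ honest}}q_i\ge n/6$, and the honest parties all decide $0$ with
probability at most
\[
 \prod_{i\text{ honest}}(1-q_i)\le e^{-n/6}.
\]
Similarly, if $v=0$ then a common decision $1$ is not a success. Otherwise
$\sum_{i\text{ honest}}(1-q_i)\ge n/6$, and that decision has probability at
most $e^{-n/6}$. The probability of success is thus at most
$\varepsilon/4+2e^{-n/6}\le\varepsilon$, which establishes
Theorem~\ref{thm:lower}.\qed

\subsection{Overlapping lists of committees can be shortened quickly}
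\noindent\textbf{Commentary:}
The protocols of~\cite{BPV,GPV} spend their $O(\log n)$ rounds on deterministic
agreement among committees of logarithmic size. Committees that large are used
because there are polynomially many in play and all must be reliable. We
postpone agreement and first reduce the number in play. The parties hold
different lists, and we maintain only that these lists have a common member.
Each committee enters a lottery, which the adversary can bias but not control.
A party with a short list keeps all of it. If anyone has a long list, then some
committee on it wins in everyone's eyes. Each step takes $m$ committees to
$m^{1-\gamma}$, much like the sifting used by Alistarh and Aspnes~\cite{AA} in
shared memory.

\medskip
From now on let $t=\lfloor(n-1)/3\rfloor$. We use the \emph{gradecast} of
Feldman and Micali~\cite{FM}. It is a deterministic polynomial-time protocol of
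three rounds, needing no privacy, in which a dealer distributes a message and
each party outputs a message with a grade in $\{0,1,2\}$. With at most $t$
corrupt parties it has the following properties.
\begin{enumerate}
\item[(G1)] If the dealer is honest, every honest party outputs its message
with grade $2$.
\item[(G2)] If some honest party has grade $2$, every honest party has a
positive grade.
\item[(G3)] All honest parties with positive grades output the same message.
\end{enumerate}

An \emph{$(\ell,\alpha)$-committee} is a set of at most $\ell$ parties, at
least $\alpha\ell$ of which are honest. To \emph{split} such a committee $C$
into $a$ bins, each member gradecasts a uniformly random element of $[a]$.
Put $s=\ell/a$. Let $X_p(b)$ be the set of members from which party $p$ obtains
bin $b$ with grade $2$, and $Y_p(b)$ the set from which it obtains $b$ with a
positive grade. Bin $b$ is \emph{light for $p$} if $|Y_p(b)|\le s$. A set $Q$
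is a \emph{candidate for $p$} if $X_p(b)\subseteq Q\subseteq Y_p(b)$ for some
bin $b$ that is light for $p$. Each party has at most $a2^s$ candidates. The
split is \emph{good} if every bin is chosen by at least $(\alpha-1/20)s$ honest
members.

\begin{lemma}\label{lem:split}
Some bin is light for all honest parties, and some set is a candidate for all
honest parties. The split is good with probability at least $1-ae^{-s/800}$,
and in that case every candidate for an honest party is an
$(s,\alpha-1/20)$-committee.
\end{lemma}

\begin{proof}
All unions here are over honest $p$. By (G3), the $a$ sets $\bigcup_pY_p(b)$
are disjoint subsets of $C$, so one of them has size at most $s$. That bin $b$
is light for all honest parties, and by (G2) and (G3) the set
$\bigcup_pX_p(b)$ is a candidate for all of them.

The number of honest members choosing a given bin is binomial, with mean
between $\alpha s$ and $s$. By Chernoff's bound it falls more than $s/20$ below
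its mean with probability at most $e^{-s/800}$. Finally, by (G1), a candidate
contains every honest member that chose its bin.
\end{proof}

Suppose next that each honest party $p$ holds a list $\cL_p$ of at most $m$
sets, where the bound $m$ is known to all. In an \emph{echo} round, in the
spirit of~\cite{Br}, each party sends its list to everyone, and lists longer
than $m$ are discarded. Let $\cH_p$ consist of the sets that $p$ receives from
at least $n-t$ parties, and $\cW_p$ of those it receives from at least $t+1$.
Since $n-2t\ge t+1\ge n/3$, all honest $p,q$ satisfy
\begin{equation}\label{eq:echo}
 \bigcap_{i\text{ honest}}\cL_i\subseteq\cH_p\subseteq\cW_q
 \subseteq\bigcup_{i\text{ honest}}\cL_i,
 \qquad |\cW_q|\le3m.
\end{equation}
In particular, the union of the honest lists $\cH_p$ has at most $3m$ members.

After an echo, all committees on honest lists can be split in parallel. Each
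party picks an independent bin for every set it has received and belongs to,
and gradecasts the table of its choices. A missing or malformed entry counts as
no bin. A set on an honest list has reached everyone, so all its honest members
take part.

\begin{lemma}\label{lem:thin}
Let $\gamma=10^{-6}$, let $\ell$ be sufficiently large, and let
$\ell^{1/\gamma}\le m\le e^{100\ell}$. Suppose that the honest parties hold
lists of at most $m$ $(\ell,0.6)$-committees, with a common member. In six
rounds they can compute lists of at most $m^{1-\gamma}$
$(\ell,0.6)$-committees that have a common member with probability at least
$1-1/\ell$. The computation is polynomial in $n$ and $m$.
\end{lemma}

\begin{proof}
Choose a power of two $a$ such that $s=\ell/a$ lies between $(\log m)/200$ and
$(\log m)/100$. Put $M=m^{1-2\gamma}$. The parties proceed as follows.
\begin{enumerate}
\item Echo, and replace $\cL_p$ by $\cH_p$. The honest lists still have a
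common member, and their union $\cU$ now has at most $3m$ members.
\item Echo again, with the bound $3m$. From here on, $\cH_p$ and $\cW_p$ refer
to this second echo, so they are subsets of $\cU$.
\item Split the committees into $a$ bins each.
\item When the gradecasts are over, each member of each committee tosses a
fresh bit for that committee, equal to $1$ with probability $2^{-40}$, and
sends it to everyone. A committee \emph{wins for $p$} if, for some bin $b$ that
is light for $p$, at least $s/2$ members of $Y_p(b)$ sent $1$ to $p$.
\item The new list of $p$ consists of the members of $\cW_p$ that win for $p$,
together with all of $\cH_p$ if $|\cH_p|\le2M$. It is truncated if it has more
than $m^{1-\gamma}$ members.
\end{enumerate}
The new lists lie in $\cU$ and have the required length. It remains to find a
common member. Condition on the first two steps.

We first show that truncation is unlikely. Consider $C\in\cU$ whose split is
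good, and a bin $b$ that is light for an honest $p$. Then $Y_p(b)$ has between
$0.55s$ and $s$ honest members, namely those that chose $b$, and at most
$0.45s$ corrupt ones. A win through this bin needs at least $s/20$ of those
honest members to toss $1$. This event does not depend on $p$, and has
probability at most $2^s2^{-40s/20}=2^{-s}$.

Call $C$ \emph{marked} if its split is not good or it wins for some honest
party. Since $a\le\ell\le m^\gamma$, Lemma~\ref{lem:split} shows that $C$ is
marked with probability at most
\[
 a\bigl(e^{-s/800}+2^{-s}\bigr)\le2m^{\gamma-1/160000}\le2m^{-5\gamma}.
\]
By Markov's inequality, at most $M$ members of $\cU$ are marked, except with
probability $6m^{-3\gamma}$. In that case each new list has at most
$3M\le m^{1-\gamma}$ members before truncation, and nothing is removed.

If $|\cH_p|\le2M$ for every honest $p$, then by~\eqref{eq:echo} the old common
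member enters all the new lists. Otherwise fix an honest $p$ with
$|\cH_p|>2M$, and condition on the third step as well. Either more than $M$
members of $\cH_p$ have splits that are not good, an event already accounted
for, or at least $M$ have good splits. For each of the latter, fix a bin that
is light for all honest parties. With probability at least
$2^{-40s}\ge m^{-1/2}$, all honest members of that bin toss $1$, and then the
committee wins for every honest party. These events are independent for
different committees, so one of them occurs except with probability
$\exp(-Mm^{-1/2})$. As $\cH_p\subseteq\cW_q$ for every honest $q$, that
committee enters all the new lists.

The total probability of failure is at most
$6m^{-3\gamma}+\exp(-m^{1/2-2\gamma})\le m^{-\gamma}\le1/\ell$.
\end{proof}

\subsection{Proof of Theorem 2}
\noindent\textbf{Commentary:}
Once only polylogarithmically many committees remain, we can split them into
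sets of size $O(\log\log n)$ and expect each of these to contain an honest
party. One honest member is enough for a set to lead the whole network to
agreement, in time proportional to its size. Each set first leads an agreement
on whether it is itself on the list. The first set accepted then leads the
agreement on the actual bits.

\medskip\noindent\textbf{Proof:}
We recall the phase-king method of Berman, Garay and Perry~\cite{BGP}.
A \emph{poll} takes two rounds. First, each party sends its current bit to
everyone. Second, it sends $b$ if it received $n-t$ copies of $b$, and $\bot$
otherwise. A party that receives $t+1$ copies of $b$ in the second round adopts
$b$, and it is \emph{sure} if it receives $n-t$ copies. Two sets of $n-t$
parties share an honest party, so honest parties never send opposite bits in
the second round. Consequently, if one honest party is sure of $b$, all of them
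adopt $b$. If they all start with $b$, they all become sure of $b$.

For a set $Q$, the procedure $\King(Q)$ goes through the members $j\in Q$ in
order. For each $j$ the parties hold a poll, then $j$ sends its bit to
everyone, and the parties that are not sure adopt it. We pad with phases that
have no king to reach a prescribed length. If the honest parties are unanimous,
they remain so, even when they disagree about $Q$. If they all use the same
$Q$, and $Q$ has an honest member, they are unanimous from that member's phase
onwards. For bounded $n$ we simply run $\King([n])$, so assume that $n$ is
large.

The protocol repeats the following \emph{epoch}. Each party's current bit is
initially its input.
\begin{enumerate}
\item Split the $(n,2/3)$-committee $[n]$ into $a$ bins, where $a$ is a power
of two and $\ell=n/a$ lies between $1600\log n$ and $3200\log n$. Each party
lists its candidates. There are at most $a2^\ell\le e^{2\ell}$ of them.
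\item Starting with $m=e^{2\ell}$, apply Lemma~\ref{lem:thin} and replace $m$
by $m^{1-\gamma}$, until $m<m_*:=\ell^{1/\gamma}$.
\item Echo with the bound $m_*$. Split the committees into $a'$ bins each,
where $a'$ is a power of two and $s=\ell/a'$ lies between $2400\log m_*$ and
$4800\log m_*$. The \emph{final list} of $p$ consists of its candidates from
all the committees in $\cH_p$. Each party sends its final list to everyone.
\item In parallel for all sets $Q$ of size at most $s$, run $\King(Q)$ on
auxiliary bits, where a party starts with $1$ if $Q$ is on its final list and
with $0$ otherwise. A party \emph{accepts} $Q$ if it ends with $1$.
\item Each party takes the lexicographically first set $Q$ it accepted, or
$\emptyset$ if there is none, and runs $\King(Q)$ on the current bits.
\item Hold a poll. An undecided party that is sure decides on its bit, takes
part in one more epoch, and halts.
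\end{enumerate}
Step 2 consists of $O(\log\ell)$ applications of the lemma. In steps 4 and 5
we use $\lfloor s\rfloor=O(\log\ell)$ phases. An epoch therefore has a fixed
length of $O(\log\log n)$ rounds.

All lists have polynomial length, and overlong messages are discarded. To make
step 4 polynomial too, a party runs only the instances for sets it received at
the end of step 3, and silence is read as the message $0$. This changes
nothing. If $Q$ is on an honest final list, every honest party runs its
instance. If it is not, the honest parties all start with $0$, and would send
only zeros and end with $0$.

We claim that, whatever happened earlier, an epoch in which all honest parties
take part makes them unanimous with probability $1-o(1)$. By
Lemma~\ref{lem:split}, step 1 produces lists of $(\ell,0.6)$-committees with a
common member, except with probability $ne^{-\ell/800}\le1/n$. Step 2
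preserves this, except with probability $O((\log\ell)/\ell)$. In step 3 the
honest lists $\cH_p$ have a common member and a union of size at most $3m_*$.
The splits of all these committees are good except with probability
\[
 3m_*\,\ell\,e^{-s/800}\le3/m_*.
\]
Suppose that none of these failures occurs. Then the honest final lists have a
common member, and every set on any of them contains an honest party. In
step 4 the honest parties agree about each such set, accept the common member,
and reject every set that is on no honest final list. In step 5 they therefore
use the same $Q$, which has an honest member, and they become unanimous. This
proves the claim. After step 6 of such an epoch all honest parties have
decided.

Finally, consider the first epoch in which an honest party decides, say on
$b$. All honest parties hold $b$ at its end, and all take part in the next
epoch. Unanimity is always preserved, so by the end of that epoch they have all
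decided $b$, and one epoch later they have all halted. If the honest inputs are
all equal, that bit is decided in the first epoch. Thus the decisions are
always correct, and the number of epochs is $O(1)$, both in expectation and
with probability $1-o(1)$. This establishes Theorem~\ref{thm:upper}.\qed

\end{document}
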